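\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\eps}{\varepsilon}
\newcommand{\z}{\langle z\rangle}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{The Freiheitssatz for group algebras of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field, $F$ a free group, and $H$ the subgroup generated by all but one of a set of free generators of $F$. We prove that the ideal of $kF$ generated by an element $r$ has zero intersection with $kH$, unless $r$ can be brought into $kH$ by multiplying it on the left and right by elements of $F$. This is the Freiheitssatz proposed by G.\,M.\,Bergman. It implies that free groups are \emph{resistant}: over every field, every non-monomial element of $kF$ generates a proper ideal.

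In contrast, we show that a direct product of two nonabelian groups is never resistant. This answers two further questions of Bergman, on direct products and on right-angled Artin groups.
\end{abstract}
\maketitle

\section{Starting point: two questions about free groups}\label{S.intro}

Bergman \cite{B} calls a group $G$ \emph{resistant} if, for every field $k$, every element of $kG$ with at least two terms generates a proper two-sided ideal. Many groups fail to be resistant, and the only positive examples in \cite{B} are the torsion-free abelian groups. The question behind that paper is whether free groups are resistant \cite[Question~2]{B}. It is shown there that no \emph{binomial} in a free group algebra generates the improper ideal.

Bergman also asks whether something much stronger holds, namely an analog for group algebras of Magnus's Freiheitssatz \cite{Magnus} for one-relator groups \cite[Question~23]{B}. We shall prove that it does.

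\begin{theorem}\label{T.main}
Let $k$ be a field, $F$ the free group on a set $Y\sqcup\{x\}$, and $H$ the subgroup generated by $Y$. Suppose $r\in kF$ cannot be written $g\,s\,g'$ with $g,g'\in F$ and $s\in kH$. Then the ideal $(r)$ of $kF$ has zero intersection with $kH$.
\end{theorem}

No more relators could be allowed, since $r=g\,s\,g'$ implies $s\in(r)$. In \cite{B} the hypothesis is expressed in terms of words. An element $r$ is called \emph{strongly reduced} if the reduced words in its support do not all begin with the same letter, do not all end with the same letter, and, in case $1\in\supp(r)$, those other than $1$ do not all begin with one letter and end with its inverse.

\begin{corollary}\label{C.main}
Let $k$ be any field and $F$ a free group.\\[.3em]
\textup{(a)} If $r\in kF$ is strongly reduced, then every nonzero element of $(r)$ involves all the generators that $r$ involves.\\[.3em]
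\textup{(b)} Free groups are resistant. Hence so are all subgroups of ultraproducts of free groups, and all free products of torsion-free abelian groups.
\end{corollary}

The closest earlier work we know of concerns free associative algebras. Cohn \cite{Cohn74} conjectured a Freiheitssatz for these, and Makar-Limanov \cite{ML} proved it in characteristic $0$ by constructing an algebraically closed skew field out of series of differential operators. Kolesnikov \cite{Kol} showed that in that skew field, polynomial equations with more than one homogeneous component have nonzero solutions. Recently Yan, Shen and Yang \cite{YSY} used Newton iteration in a related algebra of symbols to prove Makar-Limanov's conjecture on values of low rank, again in characteristic $0$. These results do not treat inverses of the unknowns or positive characteristic. Nor can solving equations in skew fields suffice for Theorem~\ref{T.main}: the theorem applies to $r=(1-y)\,x\,(1-y)$, which has no zero in a skew field with $x\neq0$ and $y\neq 1$.

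The proof has three parts. After recalling some facts in \S\ref{S.fields}, we prove in \S\ref{S.roots} a theorem on the existence of roots, valid in every characteristic. The idea of seeking roots among series of operators is Makar-Limanov's, but we use a different ring of operators and a different induction. In \S\S\ref{S.circuits}--\ref{S.cover} we obtain from it solutions of a special sort, called circuits, and show that they can be carried down infinite cyclic coverings. This lets us imitate Magnus's induction, in the form of Howie's towers \cite{Howie}. When the induction produces no skew field in which $kH$ survives, we build a module instead from an action of $F$ on the rational line (\S\S\ref{S.stack}--\ref{S.proof}), using the stackings of Louder and Wilton \cite{LW}. Direct products are treated in \S\ref{S.products}, which can be read independently.

\section{Some facts about skew fields}\label{S.fields}

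In this section $K$ is an infinite field, all rings are $K$-algebras, $*$ denotes the coproduct over $K$, and $F(E)$ is the free group on a set $E$. By the normal form in a coproduct, the kernel of a coproduct of homomorphisms into nonzero algebras is the ideal generated by their kernels.

A \emph{semifir} is a ring whose finitely generated right ideals are free of unique rank. An $n\times n$ matrix is \emph{full} if it is not the product of an $n\times(n-1)$ and an $(n-1)\times n$ matrix. We use the following results from Cohn's theory; see \cite[Chapters~4--6]{CohnSF} and \cite[Chapter~7]{CohnFIR}.\\[.3em]
(A) The coproduct of semifirs over a common skew subfield is a semifir containing them. A directed union of semifirs is a semifir.\\[.3em]
(B) A semifir $R$ embeds in a skew field $U(R)$, generated by $R$, over which every full matrix over $R$ is invertible. Every homomorphism from $R$ to a skew field that inverts all full matrices extends uniquely to $U(R)$. (A matrix that is not full is singular over every skew field.)\\[.3em]
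(C) (Specialization lemma.) If a skew field $D$ is infinite-dimensional over its infinite center $K$, then every full matrix over $D*K\langle E\rangle$ is invertible for some values of the variables $E$ in $D$.\\[.3em]
(D) If $E$ has at least two elements, the free field $U(KF(E))=U(K\langle E\rangle)$ has center $K$.\vspace{.3em}

Thus $D*KF(E)$ is a semifir for every skew field $D$. Also, two skew fields with a common skew subfield can be \emph{amalgamated} over it, that is, embedded compatibly in a third. By a \emph{point} of $D$ we mean a family of nonzero elements of $D$ indexed by $E$.

\begin{lemma}\label{L.points}
Let $D$ be infinite-dimensional over its center $K$, let $k\subseteq K$ be algebraically closed, and let $E$ be finite.\\[.3em]
\textup{(i)} Every full matrix over $D*KF(E)$, and every full matrix over $kF(E)$, is invertible at some point of $D$.\\[.3em]
\textup{(ii)} If a matrix over $kF(E)$ is invertible at one of the points $p,\,p'$, then for all but finitely many $\lambda\in K$, the family $p+\lambda(p'-p)$ is a point at which it is invertible.
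\end{lemma}

\begin{proof}
We use Higman's trick. For $e\in E$, a column $b$ and a row $c$, the matrix $A_0+b\,e^{-1}c$ is invertible at a point if and only if
$\left(\begin{smallmatrix}A_0&b\\-c&e\end{smallmatrix}\right)$ is. Repeat this, and add a diagonal block with the elements of $E$ as entries. A matrix $A$ over $D*KF(E)$ is thus replaced by a matrix $A'$ over $D*K\langle E\rangle$ which is invertible precisely when the variables are nonzero and $A$ is invertible. If $A$ is full, then so is $A'$, by (B), and (C) applies.

A full matrix over $kF(E)$ is full over $KF(E)$ by the Nullstellensatz. It is then invertible over an amalgam of $D$ and $U(KF(E))$, hence full over $D*KF(E)$. This proves (i). For (ii), diagonalize $A'(p+\lambda(p'-p))$ over the principal ideal domain $D[\lambda]$. The diagonal entries are nonzero, so they have finitely many central roots.
\end{proof}

A family of nonzero elements of a skew field, indexed by a set $B$, will be called \emph{generic} (over $K$) if every full matrix over $KF(B)$ is invertible at it. It then generates a copy of $U(KF(B))$. A family is generic if and only if all its finite subfamilies are, and genericity is unaffected by a change of basis of $F(B)$. By (B),
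\begin{equation}\label{d.univ}
\parbox{.85\textwidth}{a family of units of a semifir $R$ which becomes generic under some homomorphism from $R$ to a skew field is generic in $U(R)$.}
\end{equation}

\begin{lemma}\label{L.generic}
Let $D$ be a skew field.\\[.3em]
\textup{(i)} For every set $Z$ and every generic family $B$ in $D$, the family $B\cup Z$ is generic in $U(D*KF(Z))$.\\[.3em]
\textup{(ii)} Suppose $(b_i)_{b\in B,\,i\in\Z}$ is generic in $D$, and $\theta$ is an automorphism of $D$ with $\theta(b_i)=b_{i+1}$. Then the $b_0$, together with $\tau$, are generic in the skew field of fractions $D(\tau;\theta)$ of the skew polynomial ring in which $\tau a=\theta(a)\tau$.\\[.3em]
\textup{(iii)} A family $B$ of at least two elements of $D$ which is generic over an infinite subfield $k\subseteq K$ is generic over $K$.
\end{lemma}

\begin{proof}
For (i), amalgamate $D$ and $U(KF(B\cup Z))$ over $U(KF(B))$, and apply \eqref{d.univ}.

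Statement (ii) goes back to Lewin \cite{Lewin}. In $U=U(KF(B\cup\{\tau\}))$ the elements $\tau^ib\,\tau^{-i}$ are generic, by \eqref{d.univ}. The skew field $U_0$ that they generate is fixed by the automorphisms $\tau\mapsto\lambda\tau$ $(\lambda\in K^\times)$, so the powers of $\tau$ are linearly independent over it. Hence $U\cong U_0(\tau;\theta)$, and this embeds in $D(\tau;\theta)$.

In (iii), the ring $R=U(kF(B))\otimes_kK$ is simple by (D), so it embeds in $D$. By \eqref{d.univ}, $B$ is generic over $k$ in $U(KF(B))$, so $R$ embeds there too, and generates it. As $R$ is a directed union of Noetherian domains, it is an Ore domain. So $U(KF(B))$ is its skew field of fractions, and embeds in $D$.
\end{proof}

\section{When does an equation have a root?}\label{S.roots}

Fix an algebraically closed field $k$, a finite set $E$, an element $r\in kF(E)$, and a generator $e\in E$, to be thought of as the unknown.

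Given an algebraically closed field $\kappa\supseteq k$ and a countably infinite set of indices $i$, let $W$ be the $\kappa$-algebra with generators $t_i$ and $h_{i,n}$ $(n\geq1)$, all commuting except that
\[
h_{i,n}\,t_i-t_i\,h_{i,n}=h_{i,n-1},\qquad\text{where } h_{i,0}=1.
\]
This will be our substitute for the Weyl algebra. It has a basis of monomials $t^ah^b$, and is a directed union of Noetherian domains, so it has a skew field of fractions $Q$. We call the $t_i$ \emph{coordinates}, and write $\kappa[t]$ and $\kappa(t)$ for the polynomials and rational functions in all of them. Both $\kappa$ and the index set will be enlarged repeatedly.

Put $\partial_ia=at_i-t_ia$. For finitely supported multi-indices put $\partial^I=\prod\partial_i^{I_i}$ and $h_J=\prod h_{i,J_i}$. Then for $\mu\in\kappa[t]$,
\begin{equation}\label{d.slice}
\partial^I(\mu h_J)=\mu h_{J-I}\ \text{ if $I\leq J$ componentwise, and $0$ otherwise.}
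\end{equation}
Each $\partial_i$ is locally nilpotent on $W$. It is also surjective on $W$, since it carries $\sum_n(-1)^n(\partial_i^na)\,h_{i,n+1}$ to $a$.

For a $\kappa$-algebra $R$, let $R\z$ be the coproduct of $R$ and $\kappa[z]$ over $\kappa$. Its component of degree $j$ is $R^{\otimes(j+1)}$. In particular, the component of degree $j$ of $\kappa[t]\z$ is the polynomial ring in $j+1$ copies $t^{(0)},\dots,t^{(j)}$ of the coordinates. Its elements are uniquely sums of \emph{terms}
\begin{equation}\label{d.term}
c(t)\ \partial^{I_1}z\cdots\partial^{I_j}z,
\quad\text{corresponding to}\quad
c(t^{(0)})\,\textstyle\prod_{l=1}^j(t^{(l)}-t^{(l-1)})^{I_l}.
\end{equation}

Let $\widehat R$ be the ring of series $\sum_{\gamma\in\R}a_\gamma T^\gamma$ over $R$, with $T$ central and with well-ordered support, such that for every $N$ the $a_\gamma$ with $\gamma\leq N$ span a finite-dimensional space. Write $v$ for the least exponent of a series, and $\lc$ for its leading coefficient. Then $\widehat\kappa$ is the algebraically closed field of Hahn series, $\widehat R$ is the completion of $R\otimes_\kappa\widehat\kappa$, and a series is a unit if its leading coefficient is. Thus $\widehat Q$ is a skew field. By \eqref{d.slice} the $h_{i,n}$ $(n\geq 0)$ are linearly independent over its center, so Lemma~\ref{L.points} applies to it.

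\begin{definition}\label{D.ball}
A \emph{ball} $\beta$ is obtained from a point $p$ of $\widehat Q$, its \emph{center}, by replacing $p_e$ with $p_e+\pi z$, where $\pi\in\widehat\kappa^{\,\times}$ and $v(\pi)>v(p_e)$. Its \emph{points} are obtained by substituting for $z$ elements $\zeta\in\widehat Q$ with $v(\zeta)\geq0$.

The entries of $\beta$ are units of $\widehat{Q\z}$, so $r(\beta)$ is defined. The \emph{form} of $\beta$ is $\lc\,r(\beta)\in Q\z$. The ball is \emph{safe} for a square matrix $A$ over $kF(E)$ if, for some square matrix $C$ over $\widehat Q$, all entries of $A(\beta)\,C-1$ have positive valuation.
\end{definition}

If a ball is safe for $A$, then $A$ is invertible at all its points. We shall prove

\begin{theorem}\label{T.root}
Suppose some ball is safe for $A$ and has a form of positive degree in $z$. Then some skew field $\widehat Q$ of the above sort has a point at which $r=0$ and $A$ is invertible.
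\end{theorem}

The proof simplifies the form by a sequence of moves. Let $W'$ be another algebra of our sort, over $\kappa'\supseteq\kappa$. Write $((\eps))$ for series in a central variable $\eps$ with real exponents, only finitely many of them below any bound. A $\kappa$-algebra embedding $W\to W'((\eps))$ extends to $Q\to Q'((\eps))$. Together with a substitution $z\mapsto\zeta+\eps^az$ $(\zeta\in W',\ a\in\R)$ it gives a homomorphism
\[
\Phi:Q\z\to Q'\z((\eps)),
\]
which we call a \emph{move}.

\begin{lemma}\label{L.move}
Let $\beta$ be safe for $A$ and have form $P$, and let $\Phi$ be a move with $\Phi(P)\neq0$. Truncate the center of $\beta$ at a sufficiently high power of $T$, apply $\Phi$, and put $\eps=T^\eta$. For all sufficiently small $\eta>0$, the result is a ball which is safe for $A$ and has form $\lc\,\Phi(P)$. Each $\lc\,p_f$ is replaced by $\lc\,\Phi(\lc\,p_f)$.
\end{lemma}

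\begin{proof}
Truncating the center and the matrix $C$ far enough out affects neither the form nor safety. So assume their entries lie in $Q\otimes\widehat\kappa$. Put $R=Q\z\otimes\widehat\kappa$, and let $\Phi_\eta:R\to\widehat{Q'\z}$ be the homomorphism described. Elements of $R$ are finite sums of tensors, so
\begin{equation}\label{d.liminf}
\liminf_{\eta\to0}\,v(\Phi_\eta g)\geq v(g)\qquad(g\in R).
\end{equation}
Write the entries of $\beta$ as $q_fT^{\gamma_f}(1-n_f)$ with $q_f\in Q^\times$, $n_f\in R$ and $v(n_f)>0$. For small $\eta$, the $v(\Phi_\eta n_f)$ are positive and bounded away from $0$, while $v(\Phi_\eta q_f)\to0$ as $\eta\to0$. This gives the last assertion, and shows that $\Phi_\eta\beta$ is a ball.

Let $\gamma=v(r(\beta))$. In $r(\beta)$, replace each $(1-n_f)^{-1}$ by $1+n_f+\dots+n_f^N$, getting $r_N\in R$. For a large $N$ independent of small $\eta$, both $r(\beta)-r_N$ and $r(\Phi_\eta\beta)-\Phi_\eta r_N$ have valuation $>\gamma+1$. Applying \eqref{d.liminf} to $r_N-T^\gamma P$, we find $\delta>0$ such that
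\[
v\bigl(r(\Phi_\eta\beta)-T^\gamma\Phi_\eta P\bigr)\geq\gamma+\delta
\]
for all small $\eta$. Since $v(\Phi_\eta P)\to0$, the new form is $\lc\,\Phi(P)$. The same estimate, applied to the entries of $A(\beta)C-1$, gives safety.
\end{proof}

Besides inclusions $W\subseteq W'$, we use three embeddings. In each case the defining relations are immediate to check.

\smallskip
\emph{The symbol embedding.} Adjoin new coordinates $\xi_{i,n}$ $(n\geq1)$, put $\xi_{i,0}=1$, and map
\[
t_i\mapsto t_i,\qquad h_{i,n}\mapsto\textstyle\sum_{j=0}^n\eps^{-j}\,\xi_{i,j}\,h_{i,n-j}.
\]
Give $h_{i,n}$ and $\xi_{i,n}$ \emph{order} $n$, and the old coordinates and $z$ order $0$. A nonzero $P\in W\z$ then goes to a series with leading term $\eps^{-\ord P}\sigma(P)$. Here the \emph{symbol} $\sigma(P)$ is the part of $P$ of top order, with each $h_{i,n}$ replaced by $\xi_{i,n}$.

Consequently $Q$ is mapped into series over the ring generated by $W'$ and $\kappa(t,\xi)$, and a leading term $\eps^{-d}c$ has $c\in\kappa(t,\xi)$ homogeneous of order $d$. So every finite-dimensional subspace of $Q$ has a basis whose images have linearly independent leading coefficients. It follows that every nonzero $P\in Q\z$ has nonzero image, with leading coefficient in $\kappa(t,\xi)\z$.

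\smallskip
\emph{The Taylor embedding.} Let $\kappa'$ be the algebraic closure of a purely transcendental extension $\kappa(\lambda_i)$. Choose positive real weights $w_i$, linearly independent over $\Q$, and map
\[
t_i\mapsto\lambda_i+\eps^{w_i}t_i,\qquad h_{i,n}\mapsto\eps^{-nw_i}h_{i,n}.
\]
Nonzero elements of $\kappa(t)$ go to units of $W'((\eps))$ with leading coefficient in $\kappa'$. If $z\mapsto\eps^az$, the term \eqref{d.term} goes to a series with leading term
\begin{equation}\label{d.Taylor}
\eps^{\,ja+w\cdot(I_1+\dots+I_j)}\ c(\lambda)\ \partial^{I_1}z\cdots\partial^{I_j}z.
\end{equation}

\emph{The Frobenius embedding.} If the characteristic is positive and $q$ is a power of it, map $t_i\mapsto t_i^q$ and $h_{i,n}\mapsto h_{i,qn}$. Commutation with $t_i^q$ is $\partial_i^q$, so this carries $\partial^Iz$ to $\partial^{qI}z$.

\begin{proof}[Proof of Theorem~\ref{T.root}]
All balls below are safe for $A$, and Lemma~\ref{L.move} will be used without mention. The move $z\mapsto\eps^{-1}z$ makes the form homogeneous, of some degree $m\geq1$. We use induction on $m$.

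Let us say we have a \emph{drop} if we reach a form with zero constant term and a nonzero component of degree $<m$. The move $z\mapsto\eps z$ then gives a homogeneous form of positive degree $<m$, and we are done.

\smallskip
\emph{Step 1: reduction to the form $(\partial^Jz)^m$.}
Apply the symbol embedding and then the Taylor embedding. The entries of the center now lie in $\widehat W$ and have leading coefficients in $\kappa$, so $r(\beta)\in\widehat{W\z}$. After the first of these moves, the form was a polynomial in $t^{(0)},\dots,t^{(m)}$ divided by nonzero polynomials in the separate $t^{(l)}$. So by \eqref{d.Taylor} it is now a nonzero sum
\[
P=\textstyle\sum c\ \partial^{I_1}z\cdots\partial^{I_m}z\qquad(c\in\kappa),
\]
whose terms all have the same total weight $w\cdot(I_1+\dots+I_m)$. Let $J$ be the multi-index of least weight that occurs. The only $I\leq J$ that occurs is $J$ itself.

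Suppose $P$ is not a scalar multiple of $(\partial^Jz)^m$. Then $m\geq2$, and by comparing weights we see that every term has some $I_l\not\leq J$. Adjoin a new coordinate $u$, and substitute $uh_J+z$ for $z$. By \eqref{d.slice} the constant term becomes $0$. The component of degree $m-1$ is the sum of all results of replacing one factor $\partial^Jz$ in one term of $P$ by $u$. By \eqref{d.term} these results are linearly independent, so we have a drop.

We may therefore assume that the form is $(Lz)^m$, where $L=\partial^J$. (Here and below we ignore a nonzero scalar factor.) For $b\in W$, let
\[
\alpha(b)=\textstyle\sum_{l=0}^{m-1}(Lz)^l\,b\,(Lz)^{m-1-l},
\]
the component of degree $m-1$ of $(Lz+b)^m$. For $b\in\kappa[t]$ this is
\begin{equation}\label{d.alpha}
\alpha(b)=\Bigl(\textstyle\sum_{l=0}^{m-1}b(t^{(l)})\Bigr)\,\prod_{l=1}^{m-1}(t^{(l)}-t^{(l-1)})^J,
\end{equation}
which is nonzero if $b\notin\kappa$. Passing to symbols, we get
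\begin{equation}\label{d.kernel}
\sigma(\alpha(b))=\alpha(\sigma(b))\neq0\qquad\text{for all } b\in W-\kappa.
\end{equation}
Note that $\alpha(1)=0$ if the characteristic divides $m$.

For $R=W$ or $\kappa[t]$, call an element of $R\z$ \emph{impure over $R$} if it is $(Lz)^m$ plus components of lower degree, but is not $(Lz-b)^m$ for any $b\in R$.

\smallskip
\emph{Step 2: we reach either a root, or a form which is impure over $W$.}
For some $\delta>0$, which we now fix, we have
\begin{equation}\label{d.state}
r(\beta)=T^\gamma\Bigl((Lz)^m+\textstyle\sum_jg_j\Bigr),\qquad
\begin{cases}v(g_j)\geq0&(j<m),\\ v(g_j)\geq\delta&(j\geq m),\end{cases}
\end{equation}
where $g_j\in\widehat{W\z}$ is homogeneous of degree $j$. Substituting $\zeta+z$ for $z$, with $\zeta\in\widehat W$ and $v(\zeta)\geq0$, recenters the ball and preserves \eqref{d.state}. Modulo terms of valuation $\geq\delta$, it adds $\alpha(L\zeta)$ to $g_{m-1}$, and replaces $g_0$ by $(L\zeta)^m+\sum_{j<m}g_j(\zeta)$.

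Fix a complement $N$ to $\alpha(W)$ in the component of degree $m-1$ of $W\z$. Fix also a linear functional $\chi:W\to\kappa$ with $\chi(1)=1$, and apply it to series coefficientwise. Since $L$ is surjective, one such substitution arranges that
\begin{equation}\label{d.N}
\text{the coefficients of $g_{m-1}$ at exponents $<\delta$ lie in $N$.}
\end{equation}
If $\alpha(1)=0$, make a second substitution with $\zeta=\mu h_J$, where $\mu\in\widehat\kappa$ is a root of the monic polynomial $X^m+\sum_{j<m}\chi(g_j(h_J))X^j$. Then $v(\mu)\geq0$, condition \eqref{d.N} is preserved, and
\begin{equation}\label{d.chi}
v(\chi(g_0))\geq\delta\quad\text{if }\alpha(1)=0.
\end{equation}

Now let $\rho=\min_{j<m}v(g_j)/(m-j)$. If $\rho\geq\delta/m$, substitute $T^{\delta/m}z$ for $z$. This gives a smaller ball satisfying \eqref{d.state}, with the same $\delta$ and with $\gamma+\delta$ in place of $\gamma$, and we repeat the process. If this goes on forever, the centers converge to a point of all these balls. At that point $r=0$, and the theorem is proved.

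Otherwise, at some stage $\rho<\delta/m$. Substitute $T^\rho z$ for $z$. The form becomes
\[
P=(Lz)^m+P_{m-1}+\dots+P_0\ \neq\ (Lz)^m,
\]
where $P_j$ is the coefficient of $T^{(m-j)\rho}$ in $g_j$. Suppose $P=(Lz-b)^m$, so that $b\neq0$. By \eqref{d.N}, $\alpha(b)=-P_{m-1}$ lies in $N$, so it is $0$. By \eqref{d.kernel}, $b\in\kappa$, and hence $\alpha(1)=0$. But then $\chi(P_0)=(-b)^m\neq0$, contradicting \eqref{d.chi}. So $P$ is impure over $W$. (In particular $m\geq2$; for $m=1$ the proof is already complete.)

\smallskip
\emph{Step 3: we reach a form which is impure over $\kappa[t]$.}
The moves $z\mapsto\zeta+z$ $(\zeta\in W)$ preserve impurity, and add $\alpha(L\zeta)$ to $P_{m-1}$. Use one to make $\ord\,P_{m-1}$ as small as possible, with $\ord\,0=-\infty$. Let
\[
d=\max_{j<m}\ \ord(P_j)/(m-j)\ \geq 0,
\]
and apply the symbol embedding with $z\mapsto\eps^{-d}z$. The new form $\bar P\neq(Lz)^m$ is the sum of $(Lz)^m$ and those $\sigma(P_j)$ with $\ord\,P_j=(m-j)d$.

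Suppose $\bar P=(Lz-\bar b)^m$ with $\bar b\in\kappa[t,\xi]$. Looking at the constant term, we see that $\bar b$ is nonzero and homogeneous of order $d$. If $d=0$, then $\bar P=P$ and $\bar b\in W$, contradicting impurity. If $d>0$, write $\bar b=\sigma(b)$ with $b\in W-\kappa$. By \eqref{d.kernel}, $\sigma(P_{m-1})=-\sigma(\alpha(b))$. So a move with $L\zeta=b$ would have lowered $\ord\,P_{m-1}$, again a contradiction. Counting the $\xi$ among the coordinates, we have reached our goal.

\smallskip
\emph{Step 4: a form $P$ which is impure over $\kappa[t]$ leads to a drop.}
Write $P$ as a sum of terms \eqref{d.term}, and call $\sum_lw\cdot(I_l-J)$ the \emph{excess} of a term. By \eqref{d.Taylor}, the Taylor embedding with $z\mapsto\eps^{-w\cdot J}z$ retains just the terms of least excess, with $c(t)$ replaced by $c(\lambda)$. The terms of degrees $0$ and $m$ have excess $0$. So if some term has negative excess, this move gives a drop.

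Assume, then, that no excess is negative. A term in which all $I_l\leq J$ must now have all $I_l=J$. Let $\phi(X)=\sum_jc_j(t)X^j$, where $c_j$ is the coefficient of $(Lz)^j$ in $P$. This is monic of degree $m$, and by \eqref{d.slice},
\begin{equation}\label{d.phi}
P(\mu h_J)=\phi(\mu)\qquad(\mu\in\kappa[t]).
\end{equation}

Suppose $\phi$ has two distinct roots in an algebraic closure of $\kappa(t)$. Apply the Taylor move just described, getting a form $\bar P$. As in \eqref{d.phi}, $\bar P(\mu h_J)=\bar\phi(\mu)$ for $\mu\in\kappa'$, where $\bar\phi=\sum c_j(\lambda)X^j$. Let $\mu\in\kappa'$ be a root of $\bar\phi$; its multiplicity is $<m$. The polynomial $\bar P(\mu h_J+z)$ takes the value $\bar\phi(\mu+\nu)$ at $z=\nu h_J$ for all $\nu\in\kappa'$. So we have a drop.

Finally, suppose $\phi=(X-\mu)^m$. Let $q$ be the largest power of the characteristic that divides $m$, with $q=1$ in characteristic $0$. The coefficient of $X^{m-q}$ shows that $\mu^q\in\kappa[t]$. If $q>1$, apply the Frobenius embedding. We get a form $P'$ for which \eqref{d.phi} holds with $qJ$ in place of $J$ and $(X-\mu')^m$ in place of $\phi$. Here $\mu'\in\kappa[t]$, because $\kappa$ is perfect. Thus $P'(\mu'h_{qJ}+z)$ has zero constant term, and we have a drop unless
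\[
P'=(\partial^{qJ}z-\mu')^m.
\]
In that case, the component of degree $m-1$ of $P'$ is, up to sign, \eqref{d.alpha} with $\mu'$ for $b$ and $qJ$ for $J$. This component is a polynomial in the $q$-th powers of the variables. Hence so is $\sum_l\mu'(t^{(l)})$, and hence so is $\mu'$. Thus $\mu'$ is the image of some $b\in\kappa[t]$ under the Frobenius embedding, and $P=(Lz-b)^m$. This contradicts impurity, and completes the proof.
\end{proof}

\section{Circuits}\label{S.circuits}

In Magnus's induction, a relation has to be solved sometimes for its highest variable and sometimes for its lowest. We therefore need a single solution in which any one of the relevant variables can be regarded as the dependent one. We borrow a name from matroid theory.

\begin{definition}\label{D.circuit}
A \emph{circuit} $(S,D)$ on a set $E$, over an infinite field $K$, consists of a finite nonempty subset $S\subseteq E$, a skew field $D$ with $K$ in its center, and values $p_e\in D^\times$ $(e\in S)$, such that every proper subfamily of $(p_e)_{e\in S}$ is generic over $K$. An element of $KF(E)$ \emph{vanishes on} the circuit if it goes to zero in $D*KF(E-S)$.
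\end{definition}

Call $r\in kF(E)$ \emph{homogeneous in} $e\in E$ if all elements of $\supp(r)$ have the same exponent sum in $e$.

\begin{proposition}\label{P.circuit}
Let $k$ be algebraically closed and $E$ finite, and suppose $r\in kF(E)$ is not homogeneous in $e_0$. Then $r$ vanishes on a circuit $(S,D)$ with $e_0\in S$, over some extension field of $k$.
\end{proposition}

\begin{proof}
Let $E^+$ consist of $E$, a second copy $\{e^*\mid e\in E\}$ of $E$, and one further symbol. Points will be indexed by $E^+$, with values in skew fields $\widehat Q$ as in \S\ref{S.roots}. A \emph{zero} is a point at which $r=0$. Let $r^e$ be the result of replacing $e$ by $e^*$ in $r$, and call $e$ \emph{active} at a point if $r^e\neq0$ there.

\smallskip
(a) \emph{There is a zero at which $e_0$ is active.}
Take $e=e_0$ as the unknown, and write $r=\sum r_j$, where $r_j\neq0$ has exponent sum $j$ in $e$. By Lemma~\ref{L.points}(i), there is a point $p$ at which all the $r_j$ are nonzero. On a small ball about $p$, the form of each $r_j$ is a nonzero constant. Apply the symbol and Taylor embeddings, using Lemma~\ref{L.move} for all the $r_j$ at once. We obtain a new point $p$ at which every $\lc\,r_j(p)$ lies in $\kappa^\times$.

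Multiplying $p_e$ by $\lambda\in\widehat\kappa^{\,\times}$ multiplies $r_j(p)$ by $\lambda^j$. So we can arrange that $\gamma=\min_jv(r_j(p))$ is attained at least twice. The Laurent polynomial
\[
\psi(X)=\textstyle\sum_{v(r_j(p))=\gamma}\lc(r_j(p))\,X^j
\]
then has a root in $\kappa^\times$. Rescaling $p_e$ again, we may assume that $1$ is a root, say of multiplicity $n$. Then $v(r(p))>\gamma$.

Let $p'$ be $p$ with $p_e$ multiplied by $1+T^\rho$. For small $\rho>0$ we have
\[
v(r(p'))=\gamma+n\rho<v(r(p)).
\]
The ball with center $p$ and $\pi=T^{v(p_e)+\rho}$ contains $p'$, so its form is nonzero and has zero constant term. Give $e^*$ the value $p'_e$. Since $r^e$ does not involve $e$, the ball is then safe for the $1\times1$ matrix $r^e$. Apply Theorem~\ref{T.root}.

\smallskip
(b) \emph{Let $p$ be a zero at which $e$ is active and a matrix $A$ over $kF(E^+)$ is invertible. Let $B$ be a full matrix over $kF(E^+-\{e\})$. Then there is a zero at which $A$ and $B$ are both invertible.}

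Take $e$ as the unknown, and choose a ball $\beta$ about $p$ small enough to be safe for $A$. By Lemma~\ref{L.points}(ii), applied to the line from $p_e$ to $p_{e^*}$, the element $r$ is nonzero at some point of $\beta$. As $r(p)=0$, the form of $\beta$ has positive degree. By both parts of Lemma~\ref{L.points}, an arbitrarily small change in the entries other than $p_e$ makes $B$ invertible. A small enough change affects neither the form nor safety for $A$. Since $B$ does not involve $e$, the new ball is safe for $A\oplus B$. Apply Theorem~\ref{T.root}.

\smallskip
Using (a), choose $S\subseteq E$ containing $e_0$, and maximal for the property that all its elements are active at some one zero.

\smallskip
(c) \emph{If $p$ is a zero at which all elements of $S$ are active, then $r$ vanishes at every point of the same skew field that agrees with $p$ on $S$.}

If not, choose a point $p'$ with $r(p')\neq0$ which differs from $p$ on a smallest possible subset $Z\subseteq E-S$, and take $f\in Z$. We may set $p_{f^*}=p'_f$. Let $p(\lambda)$ equal $p+\lambda(p'-p)$ on $Z-\{f\}$, and $p$ elsewhere. By minimality of $Z$, $p(\lambda)$ is a zero whenever its entries are nonzero. The elements of $S$ are active at $p(0)$, and $f$ is active at $p(1)$. By Lemma~\ref{L.points}(ii), all of $S\cup\{f\}$ is active at some $p(\lambda)$, contradicting maximality.

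\smallskip
Now take any finite set of pairs $(e,B)$, with $e\in S$ and $B$ full over $kF(E^+-\{e\})$. By repeated use of (b), there is a zero at which all elements of $S$ are active and all these $B$ are invertible. Form an ultraproduct of these zeros over the directed set of such finite sets, using an ultrafilter that contains all principal up-sets. We get a point of a skew field $D$ which is infinite-dimensional over its center $K\supseteq k$.

For each $e\in S$, the values indexed by $E^+-\{e\}$ are generic over $k$, and hence over $K$ by Lemma~\ref{L.generic}(iii). So $(S,D)$ is a circuit. By (c) and {\L}o\'s's theorem, $r$ vanishes for all nonzero values in $D$ of the generators in $E-S$. By Lemma~\ref{L.points}(i), $r$ is zero in $D*KF(E-S)$.
\end{proof}

\section{Carrying a circuit down a covering}\label{S.cover}

Let $\Gamma$ be a directed graph with edge set $E$. We regard reduced paths in $\Gamma$, read from left to right, as elements of $F(E)$. A \emph{path sum} is a linear combination of reduced paths with a common initial vertex and a common terminal vertex.

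For $u\in E$, let $\Gamma^u$ be the infinite cyclic covering of $\Gamma$ defined by the exponent sum in $u$. It has a copy of each vertex at each \emph{level} $i\in\Z$. Each edge $e$ has a lift $e_i$ starting at level $i$, which ends at level $i$ if $e\neq u$, and at level $i+1$ if $e=u$.

\begin{proposition}\label{P.push}
Let $(S',D')$ be a circuit on the edge set of $\Gamma^u$, and let $S\subseteq E$ be the image of $S'$. Then there is a circuit $(S,D)$ on $E$, over the same field $K$, such that whenever a path sum in $\Gamma^u$ vanishes on $(S',D')$, its image in $\Gamma$ vanishes on $(S,D)$.
\end{proposition}

\begin{proof}
For $e\in S$, let $l(e)$ and $m(e)$ be the least and greatest $i$ with $e_i\in S'$. Put
\[
B_n=\{e_{n+i}\mid e\in S,\ l(e)\leq i\leq m(e)\},\qquad C_n=B_n\cap B_{n+1}.
\]
Let $D_0=U(D'*KF(B_0-S'))$, and let $D_n\supseteq B_n$ be a copy of $D_0$ with subscripts shifted by $n$. By Lemma~\ref{L.generic}(i), deleting from $B_n$ either $e_{n+l(e)}$ or $e_{n+m(e)}$, for any one $e\in S$, leaves a generic family in $D_n$. In particular, $C_n$ is generic in both $D_n$ and $D_{n+1}$.

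Let $R$ be the ring obtained by amalgamating the chain of skew fields $D_n$ $(n\in\Z)$ along the skew subfields $U(KF(C_n))$. By (A) it is a semifir. Each $e_i$ with $e\in S$ denotes a well-defined unit of $R$, and the shift gives an automorphism $\theta$ of $U(R)$. We claim that for each $e\in S$,
\begin{equation}\label{d.claim}
\text{the family $(f_i)_{f\in S-\{e\},\ i\in\Z}$ is generic in $U(R)$.}
\end{equation}

Fix $a\in\Z$, and for $n\geq a$ put
\[
G_n=(B_a\cup\dots\cup B_n)-\{e_{a+l(e)},\dots,e_{n+l(e)}\}.
\]
We shall construct skew fields $D_a=U_a\subseteq U_{a+1}\subseteq\cdots$, with $U_n$ containing $D_a,\dots,D_n$ amalgamated as in $R$, and with $G_n$ generic in $U_n$. Given $U_n$, note that $G_n\cap B_{n+1}=C_n$, and put $Z=G_n-C_n$. By Lemma~\ref{L.generic}(i), both
\[
G_n=C_n\cup Z\qquad\text{and}\qquad G_{n+1}=(B_{n+1}-\{e_{n+1+l(e)}\})\cup Z
\]
are generic in $U(D_{n+1}*KF(Z))$. Let $U_{n+1}$ be an amalgam of this skew field and $U_n$ over $U(KF(G_n))$.

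Amalgamate $\bigcup U_n$ successively with $D_{a-1},D_{a-2},\dots$. We get a homomorphism from $R$ to a skew field in which every $G_n$ is generic. By \eqref{d.univ}, every $G_n$ is generic in $U(R)$. Every finite part of the family \eqref{d.claim} lies in some $G_n$ for a suitable $a$, so the claim follows.

Now put $D=U(R)(\tau;\theta)$. Give $e\in S$ the value $e_0$ if $e\neq u$, and $u_0\tau$ if $e=u$. By \eqref{d.claim} and Lemma~\ref{L.generic}(ii), $\tau$ and the $f_0$ $(f\in S-\{e\})$ are generic. Replacing $u_0$ by $u_0\tau$ is a change of basis, so $(S,D)$ is a circuit.

In $D*KF(E-S)$ we can define units $e_i$ for the remaining $e\in E$ as well: put $e_0=e$ if $e\neq u$, put $u_0=u\tau^{-1}$ if $u\notin S$, and put $e_i=\tau^ie_0\tau^{-i}$. A path in $\Gamma^u$ from level $a$ to level $b$ then has a value $g$ in this ring, and its image in $\Gamma$ has the value $\tau^{-a}g\,\tau^b$. On $S'$ these values are those of the circuit $(S',D')$, inside $D'\subseteq D_0$. So a path sum that vanishes on $(S',D')$ has value $0$, and its image has value $0$ too.
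\end{proof}

Call an edge of a connected graph \emph{separating} if deleting it disconnects the graph.

\begin{lemma}\label{L.side}
Suppose a nonzero path sum in a connected graph $\Gamma$ vanishes on a circuit $(S,D)$, and $f\notin S$ is a separating edge. Then $S$ lies entirely on one side of $f$.
\end{lemma}

\begin{proof}
Let $E_1$ and $E_2$ be the sets of edges on the initial and terminal sides of $f$. After multiplication on each side by a power of $f$, our path sum lies in the subalgebra $KF(E_1)*f\,KF(E_2)f^{-1}$ of $KF(E)$. Put $\Lambda=D*KF(E-S-\{f\})$. If $S$ meets both $E_1$ and $E_2$, then each $S\cap E_i$ is generic, so each $KF(E_i)$ embeds in $\Lambda$. But $\Lambda$ and $f\Lambda f^{-1}$ generate their coproduct inside $\Lambda*K[f,f^{-1}]$. So our subalgebra embeds in $D*KF(E-S)$, a contradiction.
\end{proof}

\section{Some stackings}\label{S.stack}

Consider finite connected directed graphs whose edges are labeled by elements of $Y\cup\{x\}$. A \emph{stacking} of such a graph (cf.\ \cite{LW}) is a total ordering of its vertices such that, for each label, the edges with that label define a strictly increasing partial map. The edges with a given label are then totally ordered as well. The reverse of a stacking is a stacking.

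The components that remain when the $x$-edges are deleted will be called \emph{pieces}. If every $x$-edge is separating, the pieces are the vertices of a tree. Its leaves will be called \emph{end pieces}.

\begin{lemma}\label{L.stack}
Suppose $\Delta$ has a stacking, has at least one $x$-edge, and all its $x$-edges are separating. Then $\Delta$ has a stacking in which the vertices of one end piece form an initial segment, and those of another form a final segment.
\end{lemma}

\begin{proof}
Let $f$ be an $x$-edge, and $A$ one of its two sides. In a stacking of $A$, we can compare $f$ with any $x$-edge of $A$: compare initial vertices if $f$ starts in $A$, and terminal vertices if $f$ ends in $A$. Say that $f$ is \emph{on top of} $A$, or \emph{underneath} $A$, if it is above, or below, all $x$-edges of $A$ in this sense. The following is immediate.
\begin{equation}\label{d.glue}
\parbox{.85\textwidth}{If an $x$-edge $f$ joins disjoint stacked graphs $A$ and $A'$, and is on top of $A$ and underneath $A'$, then placing all of $A$ below all of $A'$ gives a stacking of $A\cup f\cup A'$.}
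\end{equation}

We claim that if a side $A$ of $f$ has a stacking with $f$ on top, then it has one with $f$ on top which begins with an end piece of $\Delta$. Use induction on the number of $x$-edges in $A$. If there are none, $A$ is itself an end piece.

Otherwise, let $f'$ be the lowest $x$-edge of $A$. It divides $A$ into a part $A_1$ that meets $f$, and a part $A_2$, and it is underneath both. Reverse the ordering of $A_2$, so that $f'$ is on top of $A_2$. By induction, restack $A_2$ so that it begins with an end piece and $f'$ is still on top. Now place $A_2$ below $A_1$. By \eqref{d.glue} this is a stacking of $A$. The edge $f$ is still on top, since it meets $A_1$, whose ordering is unchanged, and the other vertices have been moved to the bottom. This proves the claim.

Finally, let $f$ be the highest $x$-edge of $\Delta$. It is on top of both its sides. Apply the claim to each, reverse one of the resulting stackings, and use \eqref{d.glue}.
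\end{proof}

\section{Proof of the Freiheitssatz}\label{S.proof}

\begin{proof}[Proof of Theorem~\ref{T.main}]
The hypothesis depends only on $\supp(r)$, so we may assume that $k$ is algebraically closed.

\smallskip
\emph{The tower.}
Let $\Gamma_0$ have one vertex, and one loop for each generator occurring in $r$. Regard $r$ as a path sum $r_0$ in $\Gamma_0$. Suppose we have a graph $\Gamma_i$ which is the union of the paths of a path sum $r_i$, and that $r_i$ is homogeneous in some nonseparating edge $u$. Then $r_i$ lifts to a path sum $r_{i+1}$ in $\Gamma_i^u$. Let $\Gamma_{i+1}$ be the union of its paths.

The immersion $\Gamma_{i+1}\to\Gamma_i$ is surjective. It is not an isomorphism, because a simple cycle through $u$ has no closed lift. So the number of vertices increases. That number is at most $1$ plus the sum of the lengths of the words in $\supp(r)$, so the process stops. We end with a graph $\Gamma$ and a path sum $\tilde r$ which is not homogeneous in any nonseparating edge.

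Label each edge of each $\Gamma_i$ by its image in $\Gamma_0$. Then $\Gamma$ has a stacking, as in \cite{LW}: order the vertices of $\Gamma_{i+1}$ first by their images in $\Gamma_i$, and then by level. By repeated use of Proposition~\ref{P.push},
\begin{equation}\label{d.down}
\parbox{.85\textwidth}{each circuit on the edge set of $\Gamma$ yields a circuit on $Y\cup\{x\}$, whose set $S$ consists of the labels of the original set. If a path sum vanishes on the former, then its label vanishes on the latter.}
\end{equation}

\emph{Case 1: $\tilde r$ vanishes on some circuit containing an $x$-edge.}
By \eqref{d.down}, $r$ vanishes on a circuit $(S,D)$ with $x\in S$. Since $S-\{x\}$ is generic, the resulting map $kF/(r)\to D*KF(Y-S)$ is injective on $kH$, as required.

\smallskip
\emph{Case 2: $\tilde r$ vanishes on no such circuit.}
By Proposition~\ref{P.circuit}, every $x$-edge of $\Gamma$ is then separating. If at most one piece of $\Gamma$ contained a cycle, $r$ would have the excluded form $g\,s\,g'$. So at least two pieces contain cycles. Let $\Delta$ be the smallest connected union of pieces and $x$-edges containing all such pieces. Then $\Gamma$ deformation retracts to $\Delta$, and every end piece of $\Delta$ contains a cycle.

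Stack $\Delta$ as in Lemma~\ref{L.stack}, with end pieces $\Pi_-$ at the bottom and $\Pi_+$ at the top. Let $b_\pm$ be the vertex at which $\Pi_\pm$ meets an $x$-edge of $\Delta$. Each $\Pi_\pm$ contains a nonseparating edge. By Proposition~\ref{P.circuit}, $\tilde r$ vanishes on a circuit $(S_\pm,D_\pm)$ containing that edge, over a field $K_\pm$. This circuit contains no $x$-edge, so by Lemma~\ref{L.side}, $S_\pm$ lies in $\Pi_\pm$.

Let $\fa_\pm$ be the ideal of elements of $K_\pm\pi_1(\Pi_\pm,b_\pm)$ that vanish on this circuit. The labels of its elements lie in $K_\pm H$. Apply \eqref{d.down}, and give the value $1$ to the generators outside the resulting set $S\subseteq Y$. We obtain a nonzero right $K_\pm H$-module $V_\pm$ annihilated by these labels. In particular, $\fa_\pm$ is a proper ideal.

Multiplying $\tilde r$ on both sides by paths, we may regard it as an element of $k\pi_1(\Delta)$, at any base point we like. This changes neither the ideal $(r)$ nor the circuits on which $\tilde r$ vanishes. With base point $b_+$, the group $\pi_1(\Delta)$ is the free product of $\pi_1(\Pi_+,b_+)$ and a group of loops that use no edge of $\Pi_+$. So evaluation on $(S_+,D_+)$ is the coproduct of a map with kernel $\fa_+$ and an injective map. Hence $\tilde r$ lies in the ideal generated by $\fa_+$. Likewise it lies in the ideal generated by $\fa_-$. Extend scalars in $\fa_\pm$ and $V_\pm$ to a common extension field $K$ of $K_-$ and $K_+$ over $k$.

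Now $K\pi_1(\Delta)$ is the coproduct of copies of $K\pi_1(\Pi_-)$ and $K\pi_1(\Pi_+)$, and a third group algebra. Choose bases of these three algebras which contain $1$ and, in the first two cases, contain a basis of $\fa_\pm$. The alternating words in the basis elements other than $1$ form a basis of the coproduct. The ideal generated by $\fa_\pm$ is spanned by the words having a letter in $\fa_\pm$. So $\tilde r$ is a combination of words having a letter in each of $\fa_-$ and $\fa_+$. Passing to labels, we find that $r$ lies in the ideal of $KF$ generated by products
\begin{equation}\label{d.products}
a_-\,g\,a_+\qquad\text{and}\qquad a_+\,g^{-1}\,a_-,
\end{equation}
where $a_\pm\in KH$ annihilates $V_\pm$, and $g$ is the label of a path in $\Delta$ from $b_-$ to $b_+$. It remains to construct a $KF$-module which is faithful over $KH$ and is annihilated by all these products.

Map the vertices of $\Pi_-$ to $0$, those of $\Pi_+$ to $1$, and the other vertices of $\Delta$, in the order of the stacking, to distinct rationals in the interval $(0,1)$. The edges outside $\Pi_-\cup\Pi_+$ define, for each generator, a strictly increasing partial map of $\Q$. Extend these to order-automorphisms of $\Q$, in such a way that each $y\in Y$ fixes everything outside $(0,1)$. We get a right action of $F$ on $\Q$ in which each edge of $\Delta$ agrees with the action of its label. Hence $0\,g=1$ for every $g$ in \eqref{d.products}.

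Let $M$ be a vector space over $K$ of sufficiently large infinite dimension. Give it three $KH$-module structures $M_-$, $M_0$, $M_+$, which are direct sums of copies of $V_-$, of $KH$, and of $V_+$ respectively. On $V=\bigoplus_{\omega\in\Q}M\otimes\omega$ define
\[
(m\otimes\omega)\,x=m\otimes\omega x,\qquad (m\otimes\omega)\,y=my\otimes\omega y\quad(y\in Y),
\]
where $my$ is computed in $M_-$ if $\omega<0$, in $M_0$ if $0\leq\omega<1$, and in $M_+$ if $\omega\geq1$. These maps are invertible, so $V$ is a $KF$-module. Write $V_{<0}$ for the sum of the summands with $\omega<0$, and so on.

The subspaces $V_{<0}$, $V_{\geq0}$, $V_{<1}$ and $V_{\geq1}$ are $H$-invariant. Moreover $a_-$ annihilates $V_{<0}$, and $a_+$ annihilates $V_{\geq1}$. Therefore
\[
Va_-\,g\subseteq V_{\geq0}\,g=V_{\geq1},\qquad Va_+\,g^{-1}\subseteq V_{<1}\,g^{-1}=V_{<0}.
\]
So the products \eqref{d.products} annihilate $V$, and hence so does $r$. On the other hand, $M\otimes0\cong M_0$ is a faithful $KH$-module. Thus $(r)\cap kH=0$.
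\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.main}]
For (a), let $r$ be strongly reduced and involve $x$. By the theorem, it suffices to rule out an equation $r=g\,s\,g'$ with $s\in kH$. We may assume that $g$ does not end, and $g'$ does not begin, with a letter from $Y^{\pm1}$. Then the words $ghg'$ with $1\neq h\in H$ are reduced as written, and $g,g'$ are not both $1$.

If $g=1$, all words in $\supp(r)$ end with the last letter of $g'$. If $g\neq1$, they all begin with the first letter of $g$, unless $1\in\supp(s)$ and $g'$ is a reduced product $g^{-1}g''$. In that case, if $g''\neq1$ they all end with the last letter of $g''$. If $g''=1$, then $1\in\supp(r)$, and the other words all begin with the first letter of $g$ and end with its inverse. Each possibility contradicts the assumption that $r$ is strongly reduced.

For (b), let $r$ have at least two terms. Among the elements $g\,r\,g'$ $(g,g'\in F)$, choose one minimizing the sum of the lengths of the words in its support. It is strongly reduced and involves some generator, so $1\notin(r)$ by (a). The remaining assertions follow from \cite[Corollary~16 and Proposition~17]{B}.
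\end{proof}

We remark that Theorem~\ref{T.main} also contains the Freiheitssatz for free associative algebras, with no restriction on the characteristic. If $r\in k\langle Y,x\rangle$ has degree $d>0$ in $x$, then substituting $x+x^{-1}$ for $x$ gives an element of $kF$ having terms of exponent sums $d$ and $-d$ in $x$. Such an element is not of the form $g\,s\,g'$.

\section{Which direct products are resistant?}\label{S.products}

Bergman asks whether direct products of resistant groups are resistant, and whether right-angled Artin groups are resistant \cite[Questions~19 and~21]{B}. Both answers are negative, because of the following example.

\begin{theorem}\label{T.product}
Let $x,y$ be noncommuting elements of a group $G$, and $x',y'$ noncommuting elements of a group $G'$. Put $a=xy-yx$ and $a'=x'y'-y'x'$. Then for every field $k$,
\[
r=1+(1+xx')\,a\,a'
\]
is a non-monomial element of $k(G\times G')$ which generates the improper ideal.

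Consequently, a direct product of two groups is resistant if and only if both are resistant and at least one is abelian.
\end{theorem}

\begin{proof}
Applying the augmentation map of either factor carries $r$ to $1$. So if $r$ had at most one term, it would equal $1$. Then $a\otimes a'+xa\otimes x'a'=0$, so $xa$ would be a scalar multiple of $a$. But this would force $x\cdot yx\in\{xy,\,yx\}$, and hence $x=1$.

Suppose $r$ lies in a maximal ideal, and let $R$ be the simple quotient ring, with center $C$. For $w=gg'$ with $g\in G$ and $g'\in G'$, we have in $R$
\[
w+a\,w\,a'+(xa)\,w\,(x'a')=g'\,r\,g=0.
\]
Such elements $w$ span $R$. The ring $R\otimes_CR^{\mathrm{op}}$ is simple, so it acts faithfully on $R$. Hence
\[
1\otimes1+a\otimes a'+xa\otimes x'a'=0\quad\text{in }R\otimes_CR.
\]
The dimensions of the $C$-spans of $\{1,a,xa\}$ and of $\{1,a',x'a'\}$ therefore add up to at most $3$. By symmetry we may assume that $a$ and $xa$ lie in $C$. If $a\neq0$, then $x\in C$, so that $a=xy-yx=0$ after all. Thus $a=0$ in $R$, and $0=r=1$, a contradiction.

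For the last assertion, recall that subgroups of resistant groups are resistant \cite[Corollary~16]{B}. Resistant abelian groups are torsion-free \cite[Corollary~5]{B}, and the direct product of a resistant group with a torsion-free abelian group is resistant \cite[Proposition~20]{B}.
\end{proof}

Thus the free group $F_2$ of rank $2$ is resistant, but $F_2\times F_2$ is not. Nor, therefore, is any right-angled Artin group whose defining graph has an induced cycle of length four. We do not know whether this is the only obstruction.

\begin{question}\label{Q.RAAG}
Is every right-angled Artin group whose defining graph has no induced cycle of length four resistant?
\end{question}

We also leave open Bergman's question of whether free products of arbitrary resistant groups are resistant \cite[Question~18]{B}.

\end{document}
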